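# Jacquet modules of the discrete series and residues of the μ-function over a local field

Claude

*Autonomous unpublished manuscript*

**Résumé:** *Pour un groupe réductif connexe sur un corps local quelconque, nous calculons tous les modules de Jacquet de la somme des séries discrètes pondérées par leur degré formel. Les coefficients sont des résidus de Jeffrey–Kirwan de la fonction μ.*

**Summary:** *Let $G$ be a connected reductive group over any local field. We give a closed formula for every Jacquet module of the sum of the discrete series of $G$, weighted by formal degrees. The formula is an expansion in standard modules whose coefficients are Jeffrey–Kirwan residues of Harish-Chandra's $\mu$-function. It gives the character of this sum at every regular element that is not compact modulo the centre. It also extends Heiermann's criterion by poles of maximal order from cuspidal data over $p$-adic fields to square-integrable data over all local fields.*

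## Contents

Introduction

1. Notation and preliminaries
2. The Plancherel formula and the Paley–Wiener theorem
3. The residue theorem
4. The spectral identity at non-compact elements
5. The decomposition of the Jacquet modules

Annex A: A split group of type $G_2$

Annex B: The group $\mathrm{Spin}(4,1)$

Index of notation

References

## Introduction

Let $G$ be the group of points of a connected reductive group over a local field $F$. For non-archimedean $F$, Heiermann [H] settled a conjecture of Silberger. A cuspidal representation of a Levi subgroup, unitary on the centre of $G$, supports a square-integrable representation exactly when it is a pole of $\mu$ of order equal to the parabolic rank. The residues arising in [H] also encode formal degrees and the position of the discrete series in induced representations. Outside the regular case they were not evaluated there.

We evaluate these residues and show that they determine entire Jacquet modules. For a Levi subgroup $L$, let $\mathcal E(L)$ be the set of its irreducible essentially square-integrable representations. With $d$ the formal degree, put
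$$\mathfrak D_L=\sum_{\tau\in\mathcal E(L)}d(\tau)\,\tau .$$
This formal sum has finitely many terms for each infinitesimal character. For every parabolic subgroup $P=MU$ we prove
$$r_P\,\mathfrak D_G=\sum_{L}\frac1{|W^M(L)|}\sum_{\tau\in\mathcal E(L)}\kappa_Q(\tau)\,d(\tau)\,i_L^M\tau .\tag{\#}$$
Here $r_P$ is the Jacquet functor (the Euler characteristic of $\mathfrak u$-homology if $F=\mathbb R$). The group $L$ runs over the Levi subgroups of $M$ up to conjugacy. The parabolic subgroup $Q\subset P$ has Levi factor $L$ and is chosen so that $\Re\tau$ is antidominant for $Q\cap M$.

The constant $\kappa_Q(\tau)$ is elementary. Decompose the leading term of $\mu$ at $\tau$ into partial fractions. Let $a_B$ be the coefficient of $\prod_{\alpha\in B}\langle\lambda,\alpha^\vee\rangle^{-1}$, for $B$ a basis of roots of $Q$. Then
$$\kappa_Q(\tau)=\sum_{B\,:\ \eta\in \mathrm{cone}(B^\vee)}\frac{a_B}{|\det B^\vee|},\tag{\#\#}$$
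where $\eta$ is any generic point close to the projection of $\Re\tau$ on the span of the coroots.

No hypothesis is made on $G$, on the characteristic or on the residue characteristic. There are three consequences.

* We obtain the character of $\mathfrak D_G$ at all regular elements that are not compact modulo the centre (**5.3**). For $p$-adic groups this is an analogue of Harish-Chandra's formula for discrete series characters on non-compact Cartan subgroups. The $\kappa_Q(\tau)$ play the role of the discrete series constants.
* Silberger's criterion holds over every local field and for all square-integrable data, once "cuspidal support" is replaced by occurrence in $r_P\mathfrak D_G$ modulo induced representations (**5.4**). Over $\mathbb R$ the version with subquotients is false (Annex B).
* We obtain a new proof of the criterion of [H], including the bound on the order of poles and the non-cancellation theorem of Opdam used there.

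Let us place this among earlier work. For real groups, stable discrete series characters are known from Harish-Chandra [HC1], Herb [He] and Goresky–Kottwitz–MacPherson [GKM]. What we add there is their expression through $\mu$, and the criterion. For classical $p$-adic groups, Jacquet modules can be computed from the classification of Mœglin–Tadić [MT] or from the Langlands correspondence [At]. For affine Hecke algebras, Opdam [O] expresses weighted multiplicities of weights as local masses of a residue distribution; this corresponds to the case of (#) where $M$ carries the cuspidal support. We know of no earlier formula for the full Jacquet modules of a general group.

The formula concerns the weighted sum and not the individual representations. It says nothing at compact elements, and the global problem raised in [H] is not addressed.

The starting point of the proof is that the Dirac measure at $1$ vanishes on non-compact elements. Herb [He] passes from discrete series characters to the Plancherel density, and we go the other way. Test functions of the kind we use appear in Lefschetz formulas such as Deitmar's [D]. The successive contour shifts come from Heckman–Opdam [HO]; see also [BS] and [DHO]. The residue is that of Jeffrey–Kirwan [JK], in the form given by Brion–Vergne [BV]. That the absence of derivatives in the Plancherel formula bounds the order of poles is an idea of Opdam [O].

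Paragraphs 1 and 2 fix notation and state the results we quote. Paragraph 3 is pure residue calculus. Paragraph 4 proves (#) modulo induced representations, and paragraph 5 deduces the theorem. The reader may begin with **5.1** and Annex A, which treats the difficult point for $G_2$ in the annex of [H].

## 1. Notation and preliminaries

**1.1** A complex group is regarded as a real one. Fix a minimal Levi subgroup $M_0$, with Weyl group $W$. All Levi and parabolic subgroups contain $M_0$. For $M\subset L$, put $W^L(M)=N_L(M)/M$.

Let $A_M$ be the split centre of $M$, and $H_M:M\to\mathfrak a_M$ the usual homomorphism, with $e^{\langle\chi,H_M(m)\rangle}=|\chi(m)|$. A $W$-invariant scalar product identifies $\mathfrak a_M$ with its dual. We write $\lambda=\lambda^L+\lambda_L$ according to $\mathfrak a_M=\mathfrak a_M^L\oplus\mathfrak a_L$. A subspace $V$ carries the Euclidean measure, and $\xi+iV$ carries $(2\pi)^{-\dim V}$ times that measure.

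Let $\Sigma^L$ be the set of reduced roots of $A_M$ in $L$, taken up to sign, and $\Sigma(P)$ the set of reduced roots in $P=MU$. Each root $\alpha$ defines a Levi subgroup $M_\alpha\supset M$. We choose $\alpha^\vee\in H_M(A_M)\cap\mathfrak a_M^{M_\alpha}$ positive on $\alpha$. The chamber of $P$ is denoted $\mathfrak a_P^+$.

**1.2** Representations have finite length. They are smooth if $F$ is non-archimedean, and Harish-Chandra modules if $F=\mathbb R$. In the first case, "infinitesimal character" means cuspidal support. Put $\pi_\lambda=\pi\otimes e^{\langle\lambda,H_M\rangle}$. For irreducible $\pi$, define $\Re\pi\in\mathfrak a_M$ by $|\omega_\pi|=e^{\langle\Re\pi,H_M\rangle}$ on $A_M$.

Let $R(M)$ be the complexified Grothendieck group. We have normalized induction $i_M^G:R(M)\to R(G)$ and the normalized Jacquet map $r_P:R(G)\to R(M)$. For $F=\mathbb R$,
$$r_P\pi=\sum_q(-1)^q\,\delta_P^{-1/2}\otimes H_q(\mathfrak u,\pi).$$
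Both maps are transitive.

We write $X\equiv Y$ if $X-Y$ is a combination of representations induced from proper Levi subgroups. By the Langlands classification, $\mathcal E(M)$ is linearly independent modulo such combinations. For $F=\mathbb R$, we have $X\equiv0$ if and only if the character of $X$ vanishes on the regular elliptic elements (see [A]).

**1.3** Consider the equivalence relation on irreducible representations of $M$ generated by two conditions: having a non-split extension, and being constituents of a representation induced from an irreducible one. An equivalence class will simply be called a *class*.

A class $\mathfrak b$ is finite. Its members share an infinitesimal character and a central character, so $\Re\mathfrak b$ is defined. The decomposition $R(M)=\bigoplus R(M)_{\mathfrak b}$ is compatible with $\equiv$. If $F$ is non-archimedean, the classes are the fibres of the cuspidal support. If $F=\mathbb R$ and $M=M_0$, they are singletons.

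**1.4** Say that $m\in M$ *contracts* $U$ if all its eigenvalues on $\mathfrak u$ have absolute value $<1$. For regular such $m$, Casselman [C] and Hecht–Schmid [HS] give
$$|\det(1-\mathrm{Ad}\,m)_{\mathfrak g/\mathfrak m}|^{1/2}\,\Theta_\pi(m)=\Theta_{r_P\pi}(m).\tag{1.4.1}$$

For a Levi subgroup $L$ and $\tau\in R(L)$, we have
$$r_P\,i_L^G\tau\equiv\sum_{w\in W/W^L,\ wL\supset M} r^{wL}_{P\cap wL}(w\tau).\tag{1.4.2}$$
In the non-archimedean case this is the geometric lemma [BZ]. For $F=\mathbb R$, an elliptic Cartan subgroup of $M$ lies in a Levi subgroup only if that subgroup contains $M$. The formula for induced characters and (1.4.1) therefore show that the two sides have the same character on regular elliptic elements contracting $U$. Translation by $A_M$ extends this to all regular elliptic elements, and **1.2** applies.

**1.5 Lemma:** *Let $Z\in R(M)$. If $r_QZ\equiv0$ for every parabolic subgroup $Q$ of $M$, including $M$, then $Z=0$.*

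*Proof:* Let $R^k$ be the span of the $i_L^Mx$ with $\dim\mathfrak a_L^M\ge k$. Suppose $Z\in R^k$. Modulo $R^{k+1}$, write $Z=\sum i_L^Mx_L$, with pairwise non-conjugate $L$ of corank $k$. By (1.4.2), $\sum_{w\in W^M(L)}wx_L\equiv0$ for each $L$. Since $i_L^M(wx_L)=i_L^Mx_L$, we get $Z\in R^{k+1}$. Finally, $R^k=0$ for large $k$. □

## 2. The Plancherel formula and the Paley–Wiener theorem

**2.1** Choose Haar measures on the Levi subgroups and unipotent radicals that are compatible with the big cells and with products of root subgroups. The measures attached to invariant forms of a Chevalley basis will do.

For irreducible $\pi$ of $M$, let $\mu_\alpha(\pi_\lambda)^{-1}$ be the scalar given by the composite of the two standard intertwining operators of $M_\alpha$. Put $\mu_M^L=\prod_{\alpha\in\Sigma^L}\mu_\alpha$. We use the following facts ([W], ch. IV–V; [HC2]; [Wa], ch. 10).

(a) If $\tau$ is a constituent of $i_M^L\pi$, then $\mu_L^G(\tau_\nu)=\prod_{\alpha\notin\Sigma^L}\mu_\alpha(\pi_\nu)$ for $\nu\in\mathfrak a_{L,\mathbb C}$.

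(b) The function $\mu_\alpha(\pi_\lambda)$ is a non-zero meromorphic function of $z=\langle\lambda,\alpha^\vee\rangle$. If $F$ is non-archimedean, it is rational in $e^{z/N}$ for some integer $N$. If $F=\mathbb R$, it is a polynomial times finitely many factors $\tan(az+b)$ with $a$ real.

(c) If $\pi\in\mathcal E(M)$, then $\mu_\alpha$ has no pole at $\pi_\lambda$ when $\langle\Re\pi_\lambda,\alpha^\vee\rangle=0$.

**2.2 Lemma:** *(i) The function $\mu_L^G(\tau_\nu)$ depends only on the class of $\tau$.*

*(ii) Let $Q$ be a parabolic subgroup of $L$ with Levi factor $M$, and $\tau$ an irreducible representation of $L$. If $r_Q\tau$ has a non-zero component in the class $\mathfrak b$, then $\mu_L^G(\tau_\nu)=\prod_{\alpha\notin\Sigma^L}\mu_\alpha(\mathfrak b_\nu)$.*

*Proof:* For non-archimedean $F$, both statements follow from (a), applied to the cuspidal support. Let $F=\mathbb R$.

(i) By (a), it suffices to treat a non-split extension $E$ of $\tau_2$ by $\tau_1\not\simeq\tau_2$. Then $A_L$ acts on $E$ by a character. Let $S$ be a parabolic subgroup with Levi factor $L$.

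Suppose that the two $\mu$-functions differ. For generic $\nu$, the composite of the intertwining operators then splits the induced module as $i_SE_\nu=V_1\oplus V_2$, with $V_1=i_S\tau_{1,\nu}$.

Take $\Re\nu$ far inside the chamber of $S$. The map $p(v)=(J_{\bar S|S}v)(1)$ sends $i_SE_\nu$ onto a twist of $E$, and $V_1$ onto the corresponding twist of $\tau_1$. By Langlands' limit formula ([Wa], §10.5), $p(v)=0$ if and only if the leading term along $A_L$ of every matrix coefficient of $v$ vanishes. This condition is compatible with direct sums. Hence $E=p(V_1)\oplus p(V_2)$ up to twist, which is a contradiction.

(ii) Modules of finite length decompose according to classes, and all Ext groups between different classes vanish ([V], §9.2). Take the least $q$ for which $\delta_Q^{-1/2}H_q(\mathfrak u_Q,\tau)$ has a non-zero component in $\mathfrak b$. Let $\pi$ be an irreducible quotient of that component. Frobenius reciprocity gives a spectral sequence ([HS], [BW])
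$$\mathrm{Ext}^p_M\big(\delta_Q^{-1/2}H_{q'}(\mathfrak u_Q,\tau),\pi\big)\Rightarrow\mathrm{Ext}_L^{p+q'}(\tau,i_Q\pi).$$
It vanishes for $q'<q$, so $\mathrm{Ext}^q_L(\tau,i_Q\pi)\ne0$. Thus $\tau$ is in the class of the constituents of $i_Q\pi$. Now apply (i) and (a). □

**2.3** Let $\mathcal E_u(L)$ be the unitary part of $\mathcal E(L)$. It carries the measure $d\tau$ that comes locally from $i\mathfrak a_L$. We normalize formal degrees so that $d(\tau)\,d\tau$ is the restriction of the Plancherel measure of $L$, and we set $d(\tau_\nu)=d(\tau)$.

With the measures of **2.1**, Harish-Chandra's theorem ([HC2], [W]; see [BP] for this normalization) states that, for $\phi\in C_c^\infty(G)$,
$$\phi(1)=\sum_{L/\mathrm{conj}}\frac1{|W^G(L)|}\int_{\mathcal E_u(L)}\mathrm{tr}\,(i_L^G\tau)(\phi)\,\mu_L^G(\tau)\,d(\tau)\,d\tau.\tag{2.3.1}$$

**2.4** Let $\mathcal P(V)$ be the space of functions $\lambda\mapsto\int u(H)e^{\langle\lambda,H\rangle}dH$ with $u\in C_c^\infty(V)$.

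A *$\mathfrak b$-form* is a linear form $e$ on $R(M)$ that vanishes on properly induced representations and on all classes other than $\mathfrak b$. Put $e_\lambda(X)=e(X_{-\lambda})$.

For every $\mathfrak b$-form $e$ and every $\varphi\in\mathcal P(\mathfrak a_M)$, there is $h\in C_c^\infty(M)$ with
$$\mathrm{tr}\,X(h)=\sum_{\lambda\in\mathfrak a_{M,\mathbb C}}e_\lambda(X)\,\varphi(\lambda),\qquad X\in R(M).\tag{2.4.1}$$
This is the trace Paley–Wiener theorem of [BDK] and [CD]. Indeed, the right side vanishes on properly induced representations and is supported on the unramified twists of finitely many irreducible ones. On such twists it is a Paley–Wiener function if $F=\mathbb R$. Otherwise it is a trigonometric polynomial, by Poisson summation.

**2.5 Lemma:** *Let $P=MU$ be proper, $h\in C_c^\infty(M)$, and let $a\in A_M$ contract $U$. For every large integer $t$, there is $\phi_t\in C_c^\infty(G)$ such that $\phi_t(1)=0$ and*
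$$\mathrm{tr}\,\pi(\phi_t)=\mathrm{tr}\,(r_P\pi)\big(h(a^{-t}\cdot)\big)\quad\text{for all }\pi.$$

*Proof:* For large $t$, every element of $a^t\,\mathrm{supp}\,h$ contracts $U$.

If $F=\mathbb R$, the map $(x,m)\mapsto xmx^{-1}$ is a submersion at such $m$. Let $\beta\in C_c^\infty(G)$ have integral $1$, and push forward the measure
$$\beta(x)\,h(a^{-t}m)\,|\det(1-\mathrm{Ad}\,m)_{\mathfrak g/\mathfrak m}|^{1/2}\,dx\,dm .$$
Then apply (1.4.1).

Otherwise, choose a compact open subgroup $K$ with an Iwahori factorization, such that $h$ is bi-invariant under $K_M=K\cap M$. For large $t$ and $m\in a^t\,\mathrm{supp}\,h$, the operator $e_Kme_K$ on $\pi^K$ induces $\delta_P^{1/2}(m)\,e_{K_M}me_{K_M}$ on the quotient $(r_P\pi)^{K_M}$. It is nilpotent on the kernel [C], so the two traces agree. A linear combination of the $e_Kme_K$ gives $\phi_t$.

In both cases the support of $\phi_t$ avoids $1$. □

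## 3. The residue theorem

Fix $M$, and put $V=\mathfrak a_M^G$ and $\ell=\dim V$. For $L\supset M$, put $V_L=\mathfrak a_L^G$ and $\ell_L=\dim\mathfrak a_M^L$. The $V_L$ are the intersections of root hyperplanes.

**3.1** Let $g$ be a homogeneous rational function on $V_{\mathbb C}$, of degree $\ge-\ell$, with poles on root hyperplanes. Let $\xi\in V$ be regular. On the tube over the chamber of $\xi$, we can write $g(\lambda)=\int\check g(H)e^{-\langle\lambda,H\rangle}dH$ for a distribution $\check g$.

Call *wall* a hyperplane of $V$ spanned by coroots. Off the walls, $\check g$ is locally constant, and it is zero if $\deg g>-\ell$ [BV]. For $\eta$ off the walls, the *Jeffrey–Kirwan residue* is
$$\mathrm{JK}(g;\xi,\eta)=\check g(\eta).$$

If $g=\prod_{\alpha\in B}\langle\lambda,\alpha^\vee\rangle^{-1}$ for a basis $B$ positive on $\xi$, then $\check g$ is $|\det B^\vee|^{-1}$ times the characteristic function of $\mathrm{cone}(B^\vee)$. Fractions whose denominators do not span $V$ contribute nothing. This gives (##).

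By Laplace inversion, for $\psi\in\mathcal P(V)$,
$$\lim_{t\to\infty}\int_{\xi+iV}g(\lambda)\psi(\lambda)e^{t\langle\lambda,\eta\rangle}d\lambda=\psi(0)\,\mathrm{JK}(g;\xi,\eta).\tag{3.1.1}$$

**3.2** For each $\alpha\in\Sigma^G$, let $m_\alpha$ be a non-zero meromorphic function on a strip $|\Re z|<R$. Assume that it has polynomial growth at infinity and no pole except possibly at $0$. Let $n_\alpha\in\mathbb Z$ be the order of that pole, negative for a zero. Put
$$n_L=\sum_{\alpha\in\Sigma^L}n_\alpha,\qquad m^L=\prod_{\alpha\in\Sigma^L}m_\alpha(\langle\cdot,\alpha^\vee\rangle),\qquad m_L=\prod_{\alpha\notin\Sigma^L}m_\alpha(\langle\cdot,\alpha^\vee\rangle)\Big|_{V_{L,\mathbb C}}.$$
Let $f^L$ and $f_L$ be the leading homogeneous terms of $m^L$ and $m_L$ at $0$, and put $f=f^G$.

Fix a ball about $0$ in $V$ on which $|\langle\cdot,\alpha^\vee\rangle|<R$ for all $\alpha$. For $\psi$ holomorphic and rapidly decreasing in the tube over this ball, set
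$$I_L^{\,\xi}(\psi)=\int_{\xi+iV_L}m_L\,\psi .$$

**Proposition:** *Suppose that $n_L\le\ell_L$ for all $L\ne G$, and put $k=n_G-\ell$. For generic $\xi$ and $\eta$ in the ball,*
$$I_M^{\,\xi}(\psi)=\sum_{L\neq G}\mathrm{JK}(f^L;\xi^L,\eta^L)\,I_L^{-\eta_L}(\psi)+\mathrm{Res}(\psi).$$
*Here $\mathrm{Res}$ is a distribution at $0$ of order at most $k$, and is zero if $k<0$. If $\psi=p+(\text{higher terms})$ with $p$ homogeneous of degree $k\ge 0$, then $\mathrm{Res}(\psi)=\mathrm{JK}(pf;\xi,\eta)$.*

*Proof:* Move the contour along the segment from $\xi$ to $-\eta$. When it crosses a hyperplane $V_{L_1}$, take the residue. Move the new contour inside $V_{L_1}$ along the segment from the crossing point to $-\eta_{L_1}$, and continue in the same way. For generic $(\xi,\eta)$, only one hyperplane is crossed at a time.

Each contribution is indexed by a chain $M=L_0\subset L_1\subset\cdots$ with $\ell_{L_j}=j$. The function $m_{L_{j-1}}$ has order $n_{L_j}-n_{L_{j-1}}$ along $V_{L_j}$. By induction on $j$, a chain contributes only if $n_{L_j}=j$ for each of its members $L_j\ne G$.

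At such a step the pole is simple. The residue is $m_{L_j}\psi$ times a constant determined by $f^{L_j}$. At a step with $L_j=G$, the pole has order $k+1$. We thus obtain a formula of the stated shape, with some coefficients $R_L$.

Suppose $\psi=p+(\text{higher terms})$. Then $\mathrm{Res}(\psi)$ is a signed sum of iterated residues of $pf$. It does not change if we replace $m_M$ by $f$ and $\psi$ by $p\,\psi_0\,e^{t\langle\cdot,\eta\rangle}$, where $\psi_0\in\mathcal P(V)$ and $\psi_0(0)=1$. After this replacement, the terms with $L\ne G$ are $O(e^{-t|\eta_L|^2})$. Letting $t\to\infty$ and using (3.1.1), we find $\mathrm{Res}(\psi)=\mathrm{JK}(pf;\xi,\eta)$.

It remains to compute $R_L$. Orthogonal projection on $\mathfrak a_M^L$ sends our segments to the segments of the same procedure for $L$, started from $(\xi^L,\eta^L)$. Hence a chain ending at $L$ occurs in both procedures or in neither, and with the same sign. So $R_L$ is the value of $\mathrm{Res}$ for the group $L$ on a function equal to $1$ at $0$. This value is $\mathrm{JK}(f^L;\xi^L,\eta^L)$, both sides being zero if $n_L<\ell_L$. □

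**3.3 Lemma:** *Let $g=\prod\langle\cdot,\alpha^\vee\rangle^{-n_\alpha}$, with $n_L\le\ell_L$ for all $L$ and $n_G=\ell$. For generic $\eta$, there is $\xi$ with $\mathrm{JK}(g;\xi,\eta)\ne0$.*

*Proof:* We argue by induction on $\ell$, the case $\ell=0$ being trivial. Some $n_\alpha$ is positive, hence equal to $1$. Put $L_1=M_\alpha$. The residue $g_1$ of $g$ along $V_{L_1}$ is a non-zero multiple of a function satisfying the same hypotheses relative to $L_1$.

Choose $\xi_1\in V_{L_1}$ with $\mathrm{JK}(g_1;\xi_1,\eta_{L_1})\ne0$. Take $\xi_+$ and $\xi_-$ close to $\xi_1$, on the two sides of $V_{L_1}$. Cauchy's formula and (3.1.1) give
$$\mathrm{JK}(g;\xi_+,\eta)-\mathrm{JK}(g;\xi_-,\eta)=\pm\mathrm{JK}(g_1;\xi_1,\eta_{L_1}).$$
One of the two terms on the left is therefore non-zero. □

## 4. The spectral identity at non-compact elements

Fix a proper parabolic subgroup $P=MU$, a class $\mathfrak b$ of $M$ and a $\mathfrak b$-form $e$. Put $s=-\Re\mathfrak b$. Fix also $H_0=H_M(a)$ with $a\in A_M$ and $H_0\in -\mathfrak a_P^+\cap\mathfrak a_M^G$. The rays through such points $H_0$ are dense in $-\mathfrak a_P^+\cap\mathfrak a_M^G$.

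For $L\supset M$ and $\lambda'\in\mathfrak a^L_{M,\mathbb C}$, set
$$c_L(\lambda')=e_{\lambda'}\big(r^L_{P\cap L}\mathfrak D_L\big),\qquad c_L=c_L(0).$$
These are finite sums.

**4.1 Proposition:** *For $\varphi\in\mathcal P(\mathfrak a_M)$ and every large integer $t$,*
$$\sum_{L\supset M}\ \sum_{\lambda'}c_L(\lambda')\int_{s_L+i\mathfrak a_L}\ \prod_{\alpha\notin\Sigma^L}\mu_\alpha(\mathfrak b_{\lambda'+\nu})\ \varphi(\lambda'+\nu)\,e^{t\langle\lambda'+\nu,H_0\rangle}\,d\nu=0.\tag{4.1.1}$$

*Proof:* Take $h$ as in (2.4.1). Up to a non-zero constant, translating $h$ by $a^t$ multiplies $\varphi$ by $e^{t\langle\cdot,H_0\rangle}$.

Apply (2.3.1) to the function $\phi_t$ of **2.5**. Since $h$ kills induced representations, we may use (1.4.2). If $L\supset M$ is conjugate to $L'$, it equals $wL'$ for exactly $|W^G(L')|$ cosets $w$. Hence
$$0=\sum_{L\supset M}\int_{\mathcal E_u(L)}\sum_\lambda e_\lambda(r^L_{P\cap L}\tau)\,\varphi(\lambda)\,e^{t\langle\lambda,H_0\rangle}\,\mu_L^G(\tau)\,d(\tau)\,d\tau .$$

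Write $\lambda=\lambda'+\nu$ with $\lambda'=\lambda^L$ and $\nu=\lambda_L$, and put $\tau'=\tau_{-\nu}$. The pairs $(\tau,\lambda)$ that contribute correspond bijectively to the triples $(\tau',\lambda',\nu)$ with
$$\tau'\in\mathcal E(L),\qquad e_{\lambda'}(r^L_{P\cap L}\tau')\ne0,\qquad \Re\nu=s_L.$$
This correspondence preserves measures locally. By **2.2**, $\mu_L^G(\tau'_\nu)$ is the product appearing in (4.1.1).

It remains to check absolute convergence. Let $\Lambda_L$ be the set of $\lambda'$ that occur.

Suppose $F$ is non-archimedean. A Bernstein component contains finitely many discrete series up to unramified twist ([W], VIII.1). So $\Lambda_L$ is a finite union of cosets of a lattice in $i\mathfrak a_M^L$, and the rapid decay of $\varphi$ suffices.

Suppose $F=\mathbb R$. We use Harish-Chandra's formula for discrete series characters ([HC1]; see also [GKM]). On each chamber of a Cartan subgroup, the normalized character is a sum of a bounded number of exponentials, with coefficients bounded independently of $\tau'$. Their exponents on $\mathfrak a_M^L$ are real, lie in a fixed lattice, and define functions bounded on the chamber.

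Combine this with (1.4.1) and **1.2**. We find that $e_{\lambda'}(r^L_{P\cap L}\tau')$ is bounded and that $\Lambda_L$ lies in a translate of a lattice of $\mathfrak a_M^L$. Moreover, $x=(\Re\mathfrak b)^L+\Re\lambda'$ lies in the closed cone spanned by $\Sigma(P\cap L)$.

On the contour we have $\Re(\lambda'+\nu)=x+s$, and $\langle x,H_0\rangle\le-c|x|$ for some $c>0$. The Plancherel densities grow at most polynomially [HC2]. So the term indexed by $\lambda'$ is
$$O\big(e^{C|x|-t(c|x|-C')}\big),\tag{4.1.2}$$
where $c$ and $C'$ depend only on $H_0$ and $\mathfrak b$. This is summable for large $t$. □

**4.2** We now isolate the terms with $\lambda'=0$. From here on, $s$ denotes its projection on $V$.

**Lemma:** *For $R$ large, there are entire functions $D_\alpha$ with $D_\alpha(0)=1$ and the following properties. The functions $m_\alpha=D_\alpha\,\mu_\alpha(\mathfrak b_{\bullet})$ satisfy the assumptions at the start of **3.2**, and for $\psi\in\mathcal P(V)$,*
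$$\lim_{t\to\infty}\ \sum_{L\supset M}c_L\,I_L^{\,s_L}\big(\psi\,e^{t\langle\cdot,H_0\rangle}\big)=0.\tag{4.2.1}$$
*Terms with $c_L=0$ are omitted, and the term $L=G$ is $c_G\,\psi(0)$.*

*Proof:* We ask that $D_\alpha$ cancel the non-zero poles of $\mu_\alpha$ in the strip $|\Re z|<R$. We also ask that it vanish at every non-zero number $\langle\lambda',\alpha^\vee\rangle$ with $\alpha\in\Sigma^L$, $\lambda'\in\Lambda_L$ and $|\Re\lambda'|\le R$.

If $F=\mathbb R$, these are finitely many conditions, and we take a polynomial. Otherwise the points concerned lie in finitely many cosets of some $2\pi iN\mathbb Z$. We then take a polynomial in $e^{z/N}$ divided by a power of $z$. In both cases, multiplication by $D_\alpha(\langle\cdot,\alpha^\vee\rangle)$ preserves $\mathcal P$.

Apply (4.1.1) to
$$\varphi(\lambda)=\varphi_G(\lambda_G)\,\psi(\lambda^G)\prod_\alpha D_\alpha(\langle\lambda,\alpha^\vee\rangle),$$
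where $\varphi_G\in\mathcal P(\mathfrak a_G)$ has integral $1$ on its contour. The integration over $\lambda_G$ factors out.

The coroots of $L$ span $\mathfrak a_M^L$ and are orthogonal to $\mathfrak a_L$. Hence $\varphi$ vanishes on $\lambda'+\mathfrak a_{L,\mathbb C}$ whenever $\lambda'\in\Lambda_L$ is non-zero and $|\Re\lambda'|\le R$. For large $R$, no other non-zero $\lambda'$ occurs in the non-archimedean case. In the real case, the remaining terms have a sum tending to $0$, by (4.1.2). The terms with $\lambda'=0$ give (4.2.1). □

**4.3** Let $f$ be the leading term of $\mu_M^G(\mathfrak b_\lambda)$ at $\lambda=0$, and $n_G=-\deg f$. These are also the $f$ and $n_G$ attached to the $m_\alpha$ of **4.2**.

**Proposition:** *(i) If $e(\mathfrak D_M)=0$, then $e(r_P\mathfrak D_G)=0$.*

*(ii) If $\mathfrak b$ meets $\mathcal E(M)$, then $n_G\le\ell$. Moreover, for $\xi\in\mathfrak a_P^+\cap V$ and $\eta$ off the walls and close to $(\Re\mathfrak b)^G$,*
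$$e(r_P\mathfrak D_G)=\mathrm{JK}(f;\xi,\eta)\,e(\mathfrak D_M).$$

*Proof:* We argue by induction on $\ell$. The statement is trivial for $\ell=0$, so assume it for all $L\ne G$ containing $M$. Note that $c_M=e(\mathfrak D_M)$ and $c_G=e(r_P\mathfrak D_G)$.

(i) By induction, $c_L=0$ for all $L\ne G$. Then (4.2.1) gives $c_G=0$.

(ii) By **1.2**, some $\mathfrak b$-form has $c_M\ne0$. By (i), it is enough to treat such forms. Fix $\eta$ generic and close to $-s$, and a generic $\xi$ in the chamber of $P$. By induction,
$$n_L\le\ell_L\quad\text{and}\quad c_L=c_M\,\mathrm{JK}(f^L;\xi^L,\eta^L)\qquad (L\ne G).$$

Suppose $c_L\ne0$. By **2.2**, the product of the $\mu_\alpha$ in $m_L$ is then the $\mu$-function of an element of $\mathcal E(L)$, whose unitary axis is $\Re\nu=s_L$. By **2.1**(c), no polar hyperplane of $m_L$ passes through $s_L$. We may therefore replace $s_L$ by $-\eta_L$ in (4.2.1).

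Take $\psi(0)=1$, and put $\psi_t=\psi\,e^{t\langle\cdot,H_0\rangle}$. Since $\langle\xi,H_0\rangle<0$, we have $I_M^{\,\xi}(\psi_t)\to0$. Comparing **3.2** with (4.2.1) gives
$$\lim_{t\to\infty}c_M\,\mathrm{Res}(\psi_t)=c_G.\tag{4.3.1}$$

Put $k=n_G-\ell$, and suppose $k>0$. Then $\mathrm{Res}(\psi_t)$ is a polynomial in $t$ of degree at most $k$. Its coefficient of $t^k$ is
$$\frac1{k!}\,\mathrm{JK}\big(\langle\cdot,H_0\rangle^kf;\xi,\eta\big),$$
and (4.3.1) forces this to vanish.

As $H_0$ varies, the powers $\langle\cdot,H_0\rangle^k$ span the homogeneous polynomials of degree $k$. Hence $\mathrm{JK}(pf;\xi,\eta)=0$ for every such polynomial $p$. The argument applies to every $P$ with Levi factor $M$, so this holds for $\xi$ in every chamber. With $p=\langle\cdot,\alpha^\vee\rangle^k$ for any root $\alpha$, it contradicts **3.3**.

So $k\le0$. Then $\mathrm{Res}(\psi_t)=\mathrm{JK}(f;\xi,\eta)$, and (4.3.1) is the required formula. It extends from generic $\eta$ to all nearby $\eta$ off the walls, by local constancy. □

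## 5. The decomposition of the Jacquet modules

**5.1** For $\tau\in\mathcal E(L)$, let $f_\tau$ be the leading homogeneous term of $\nu\mapsto\mu_L^G(\tau_\nu)$ at $0$. The *order of the pole* at $\tau$ is $n(\tau)=-\deg f_\tau$. Identities between formal sums are read one infinitesimal character of $G$ at a time, so that they involve only finite sums.

**Theorem:** *Let $G$ be a connected reductive group over any local field.*

*(i) Let $\tau\in\mathcal E(L)$. Then $n(\tau)\le\dim\mathfrak a_L^G$. Let $Q$ be a parabolic subgroup with Levi factor $L$, and $\xi\in\mathfrak a_Q^+\cap\mathfrak a_L^G$. The number*
$$\kappa_Q(\tau)=\mathrm{JK}(f_\tau;\xi,\eta)$$
*is the same for all $\eta$ off the walls and close to $(\Re\tau)^G$. It is non-zero for some $Q$ if and only if $n(\tau)=\dim\mathfrak a_L^G$.*

*(ii) For every parabolic subgroup $P=MU$,*
$$r_P\mathfrak D_G\equiv\sum_{\tau\in\mathcal E(M)}\kappa_P(\tau)\,d(\tau)\,\tau.$$

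*(iii) For $L\subset M$ and $\tau\in\mathcal E(L)$, choose $Q\subset P$ with Levi factor $L$ such that $\langle\Re\tau,\alpha^\vee\rangle\le0$ for all $\alpha\in\Sigma(Q\cap M)$. Then $\kappa_P^-(\tau):=\kappa_Q(\tau)$ does not depend on this choice, and*
$$r_P\mathfrak D_G=\sum_{L\subset M\,/\,M\text{-conj}}\frac1{|W^M(L)|}\sum_{\tau\in\mathcal E(L)}\kappa_P^-(\tau)\,d(\tau)\,i_L^M\tau .$$

*Proof of (i) and (ii):* The bound, the independence of $\eta$ and (ii) are Proposition **4.3**, applied to all classes $\mathfrak b$ and all $\mathfrak b$-forms. If $n(\tau)<\dim\mathfrak a_L^G$, every $\kappa_Q(\tau)$ vanishes by **3.1**. If equality holds, then **3.3** applies, because the bound holds in every Levi subgroup containing $L$.

**5.2** *Proof of (iii):* Two choices of $Q$ differ only by roots $\alpha$ with $\langle\Re\tau,\alpha^\vee\rangle=0$. By **2.1**(c), $f_\tau$ has no pole along the corresponding hyperplanes. The two inverse Laplace transforms are therefore equal. It follows that $\kappa_P^-$ is well defined and invariant under $W^M$.

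Let $Y$ be the right side of (iii). By **1.5** and transitivity, it is enough to show that
$$r^M_{P'\cap M}Y\equiv r_{P'}\mathfrak D_G$$
for every $P'=M'U'\subset P$. By (1.4.2),
$$r^M_{P'\cap M}Y\equiv\sum_{M'\subset L\subset M}\ \sum_{\tau\in\mathcal E(L)}\kappa_P^-(\tau)\,d(\tau)\,r^L_{P'\cap L}\tau.\tag{5.2.1}$$

Fix a class $\mathfrak b$ of $M'$. Use the notation of paragraph 3 with $M'$ in place of $M$, and with $f$ the leading term of $\mu^G_{M'}(\mathfrak b_\lambda)$. Choose

* $\eta$ generic and close to $(\Re\mathfrak b)^G$,
* $\xi_P\in\mathfrak a_P^+\cap\mathfrak a_M^G$,
* $\xi'$ generic in the chamber of $P'\cap M$ in $\mathfrak a_{M'}^M$,
* $\varepsilon>0$ small.

If $\tau\in\mathcal E(L)$ contributes to the $\mathfrak b$-component of (5.2.1), then $\Re\tau=(\Re\mathfrak b)_L$, and $f_\tau=f_L$ by **2.2**. The point $\xi_P-\varepsilon\eta_L^M$ lies in the chamber of a parabolic subgroup $Q$ of the kind allowed in (iii). Hence
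$$\kappa_P^-(\tau)=\mathrm{JK}(f_L;\xi_P-\varepsilon\eta_L^M,\eta_L).$$
This does not depend on $\tau$, so we may apply (ii) to $L$.

If $\mathfrak b$ does not meet $\mathcal E(M')$, the $\mathfrak b$-components of (5.2.1) and of $r_{P'}\mathfrak D_G$ are both $\equiv0$. Otherwise each is congruent to a multiple of $(\mathfrak D_{M'})_{\mathfrak b}$, and we must prove
$$\mathrm{JK}(f;\xi_P+\varepsilon\xi',\eta)=\sum_{M'\subset L\subset M}\mathrm{JK}(f^L;\xi'^L,\eta^L)\ \mathrm{JK}(f_L;\xi_P-\varepsilon\eta_L^M,\eta_L).\tag{5.2.2}$$
Terms whose first factor vanishes are omitted.

Let $\Psi\in\mathcal P(V)$, and fix $\lambda_M\in\xi_P+i\mathfrak a_M^G$. As a function of $\lambda^M$, the product $\Psi f/f^M$ is holomorphic and rapidly decreasing in a thin tube. Apply **3.2** to the group $M$, the function $f^M$ and the pair $(\varepsilon\xi',\varepsilon\eta^M)$. Here $k\le0$ by (i). Integrating over $\lambda_M$ gives
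$$\int_{\xi_P+\varepsilon\xi'+iV}f\,\Psi=\sum_{M'\subset L\subset M}\mathrm{JK}(f^L;\xi'^L,\eta^L)\int_{\xi_P-\varepsilon\eta_L^M+iV_L}f_L\,\Psi .$$
Take $\Psi=\psi\,e^{t\langle\cdot,\eta\rangle}$ with $\psi(0)=1$, and let $t\to\infty$. By (3.1.1) we obtain (5.2.2). □

**5.3** Let $g$ be a regular semisimple element such that some eigenvalue of $\mathrm{Ad}\,g$ has absolute value $\ne1$. After conjugation, $g$ lies in $M$ and contracts $U$, for some proper $P=MU$ (see [C]). The theorem and (1.4.1) give the following.

**Corollary:** *For every infinitesimal character $\chi$ of $G$,*
$$|\det(1-\mathrm{Ad}\,g)_{\mathfrak g/\mathfrak m}|^{1/2}\sum_{\delta}d(\delta)\,\Theta_\delta(g)=\sum_{L}\frac1{|W^M(L)|}\sum_\tau\kappa_P^-(\tau)\,d(\tau)\,\Theta_{i_L^M\tau}(g).$$
*Here $\delta\in\mathcal E(G)$ has infinitesimal character $\chi$, the group $L$ runs as in **5.1**(iii), and $\tau$ runs over the elements of $\mathcal E(L)$ whose infinitesimal character induces $\chi$.*

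**5.4 Corollary:** *Let $\tau\in\mathcal E(M)$, over any local field. Then $\tau$ is a pole of $\mu$ of order $\dim\mathfrak a_M^G$ if and only if, for some $P$ with Levi factor $M$, it has a non-zero coefficient in $r_P\mathfrak D_G$ modulo induced representations. In that case some $\delta\in\mathcal E(G)$ has a non-zero component of $r_P\delta$ in the class of $\tau$.*

*Proof:* Combine (i) and (ii) of the theorem with the linear independence in **1.2**. □

Suppose that $\sigma$ is cuspidal, with $F$ non-archimedean, or that $F=\mathbb R$ and $\sigma$ is an irreducible representation of $M=M_0$. The class of $\sigma$ is then $\{\sigma\}$, and no properly induced representation involves it. So (ii) reads
$$\sum_{\delta\in\mathcal E(G)}d(\delta)\,[r_P\delta:\sigma]=\kappa_P(\sigma)\,d(\sigma).\tag{5.4.1}$$

In the non-archimedean case all terms on the left are $\ge0$, and we recover Corollary 8.7 of [H].

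In the real case we obtain the archimedean form of Silberger's criterion. The poles of maximal order are exactly the $\sigma$ that occur, for some minimal $P$, in the Euler characteristic of the $\mathfrak u$-homology of the weighted sum of discrete series.

## Annex A: A split group of type $G_2$

We use the notation of [H], Annex A, with $\alpha$ the short simple root, $\beta$ the long one and $\chi=\chi_{\omega_\alpha}$. This is the point that produces the terms (2), (7) and (10) there. We use the usual coroots.

Put $x=\langle\lambda,\alpha^\vee\rangle$ and $y=\langle\lambda,\beta^\vee\rangle$. At $\chi$, the function $\mu$ has four simple polar lines and one double zero line. For some $C>0$,
$$f_\chi=\frac{-C\,y^2}{x(x+y)(x+2y)(x+3y)}=-C\sum_{k=0}^3\frac{a_k}{y\,(x+ky)},\qquad (a_k)=\big(\tfrac16,-\tfrac12,\tfrac12,-\tfrac16\big).$$

The vector $\Re\chi$ is a positive multiple of $\alpha^\vee+\frac32\beta^\vee$. It lies in the cone spanned by $\beta^\vee$ and $\alpha^\vee+k\beta^\vee$ exactly for $k=0,1$. For the Borel subgroup $s_\alpha B$, the first of these cones is replaced by the cone spanned by $\beta^\vee$ and $-\alpha^\vee$, which does not contain $\Re\chi$. With $C'=C/|\det(\alpha^\vee,\beta^\vee)|$, we find
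$$\kappa_B(\chi)=-C'(a_0+a_1)=C'/3,\qquad \kappa_{s_\alpha B}(\chi)=-C'a_1=C'/2.$$

The two discrete series with this support satisfy $r_B\pi_1=2\chi+s_\alpha\chi$ and $r_B\pi_2=s_\alpha\chi$ [Mu]. So (5.4.1) gives
$$2d(\pi_1)=\tfrac13C'd(\chi),\qquad d(\pi_1)+d(\pi_2)=\tfrac12C'd(\chi).$$
Hence $d(\pi_2)=2\,d(\pi_1)$, in agreement with Reeder [R].

## Annex B: The group $\mathrm{Spin}(4,1)$

Parametrize the spherical principal series by $z$, so that $z=3/2$ corresponds to the infinitesimal character of the trivial representation. Up to a positive constant,
$$\mu(z)=z\,(z^2-\tfrac14)\tan\pi z .$$
The point $z=3/2$ is a simple pole, and so has maximal order.

The $K$-types of this principal series are the spherical harmonics, with highest weights $(k,0)$. The discrete series with the same infinitesimal character have lowest $K$-types $(1,\pm1)$. So no discrete series is a subquotient, and the literal form of Silberger's criterion fails over $\mathbb R$.

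The residue of $\mu$ at $3/2$ is negative. Formula (5.4.1) then shows that the inducing character occurs in the $\mathfrak u$-homology of a discrete series in odd degree.

## Index of notation

| Symbol | Where defined |
|---|---|
| $\mathcal E(L)$, $\mathfrak D_L$ | Introduction |
| $\mathfrak a_M^L$, $\Sigma^L$, $\alpha^\vee$, $W^L(M)$ | 1.1 |
| $R(M)$, $r_P$, $\Re\pi$, $\equiv$ | 1.2 |
| class $\mathfrak b$ | 1.3 |
| $\mu_\alpha$, $\mu_M^L$ | 2.1 |
| $d(\tau)$ | 2.3 |
| $\mathcal P(V)$, $\mathfrak b$-form | 2.4 |
| wall, $\mathrm{JK}$ | 3.1 |
| $f^L$, $f_L$, $n_L$, $I_L^{\,\xi}$, $\mathrm{Res}$ | 3.2 |
| $n(\tau)$, $\kappa_Q$, $\kappa_P^-$ | 5.1 |

## References

[A] *On elliptic tempered characters*, J. Arthur, Acta Math. **171**, 1993.

[At] *Jacquet modules and local Langlands correspondence*, H. Atobe, Invent. Math. **219**, 2020.

[BDK] *Trace Paley–Wiener theorem for reductive $p$-adic groups*, J. Bernstein, P. Deligne and D. Kazhdan, J. Analyse Math. **47**, 1986.

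[BP] *Plancherel formula for $GL_n(F)\backslash GL_n(E)$ and applications to the Ichino–Ikeda and formal degree conjectures for unitary groups*, R. Beuzart-Plessis, arXiv:1812.00047.

[BS] *A residue calculus for root systems*, E. P. van den Ban and H. Schlichtkrull, Compositio Math. **123**, 2000.

[BV] *Arrangement of hyperplanes I: rational functions and Jeffrey–Kirwan residue*, M. Brion and M. Vergne, Ann. ENS **32**, 1999.

[BW] *Continuous cohomology, discrete subgroups, and representations of reductive groups*, A. Borel and N. Wallach, 2nd ed., AMS, 2000.

[BZ] *Induced representations of reductive $p$-adic groups I*, J. Bernstein and A. Zelevinsky, Ann. ENS **10**, 1977.

[C] *Characters and Jacquet modules*, W. Casselman, Math. Ann. **230**, 1977.

[CD] *Le théorème de Paley–Wiener invariant pour les groupes de Lie réductifs II*, L. Clozel and P. Delorme, Ann. ENS **23**, 1990.

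[D] *Lefschetz formulae for $p$-adic groups*, A. Deitmar, Chinese Ann. Math. B **28**, 2007.

[DHO] *Residue distributions, iterated residues, and the spherical automorphic spectrum*, M. De Martino, V. Heiermann and E. Opdam, arXiv:2207.06773.

[GKM] *Discrete series characters and the Lefschetz formula for Hecke operators*, M. Goresky, R. Kottwitz and R. MacPherson, Duke Math. J. **89**, 1997.

[H] *Décomposition spectrale et représentations spéciales d'un groupe réductif $p$-adique*, V. Heiermann, J. Inst. Math. Jussieu **3**, 2004.

[HC1] *Discrete series for semisimple Lie groups I, II*, Harish-Chandra, Acta Math. **113**, 1965 and **116**, 1966.

[HC2] *Harmonic analysis on real reductive groups III*, Harish-Chandra, Ann. of Math. **104**, 1976.

[He] *Discrete series characters and Fourier inversion on semisimple real Lie groups*, R. Herb, Trans. AMS **277**, 1983.

[HO] *Yang's system of particles and Hecke algebras*, G. Heckman and E. Opdam, Ann. of Math. **145**, 1997.

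[HS] *Characters, asymptotics and $\mathfrak n$-homology of Harish-Chandra modules*, H. Hecht and W. Schmid, Acta Math. **151**, 1983.

[JK] *Localization for nonabelian group actions*, L. Jeffrey and F. Kirwan, Topology **34**, 1995.

[MT] *Construction of discrete series for classical $p$-adic groups*, C. Mœglin and M. Tadić, J. AMS **15**, 2002.

[Mu] *The unitary dual of $p$-adic $G_2$*, G. Muić, Duke Math. J. **90**, 1997.

[O] *On the spectral decomposition of affine Hecke algebras*, E. Opdam, J. Inst. Math. Jussieu **3**, 2004.

[R] *On the Iwahori-spherical discrete series for $p$-adic Chevalley groups; formal degrees and $L$-packets*, M. Reeder, Ann. ENS **27**, 1994.

[V] *Representations of real reductive Lie groups*, D. Vogan, Birkhäuser, 1981.

[W] *La formule de Plancherel pour les groupes $p$-adiques (d'après Harish-Chandra)*, J.-L. Waldspurger, J. Inst. Math. Jussieu **2**, 2003.

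[Wa] *Real reductive groups II*, N. Wallach, Academic Press, 1992.
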